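\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\TT{{\mathbb T}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\bA{{\mathbf A}}
\def\bC{{\mathbf C}}
\def\bD{{\mathbf D}}
\def\bG{{\mathbf G}}
\def\bT{{\mathbf T}}
\def\bn{{\mathbf n}}
\def\ep{\varepsilon}
\def\vp{\varphi}
\def\pa{\partial}
\def\Id{{\rm Id}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Invariant tori in electrodynamics]{Construction of invariant tori in Wheeler--Feynman electrodynamics by a parameterization method}
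\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a KAM theorem for point charges which interact through their half-retarded plus half-advanced Li\'enard--Wiechert fields. Every non-degenerate Diophantine torus of the Coulomb problem in space, maximal or whiskered, persists with the same frequency when the speed of light is large.

The equations of motion are of neutral type, with state-dependent delays of both signs. We solve them without truncation and without defining an evolution. The theorem has an {\sl a posteriori} format. Its proof is a Newton method in which the symmetries of the action take the place of the symplectic structure.

As an application, a classical atom or positive ion with any number $N\ge2$ of electrons has quasi-periodic motions with $3N-1$ independent frequencies. The frequency vectors which occur form a set of positive measure.
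\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to construct quasi-periodic bound states of relativistic point charges.

The model is the time-symmetric electrodynamics of Fokker \cite{Fokker} and of Wheeler and Feynman \cite{WF}. Each charge obeys the Lorentz force law in half the sum of the retarded and advanced fields of the other charges. When the speed of light $c$ tends to infinity, the equations reduce formally to the Coulomb problem, to which KAM theory applies. We ask whether its invariant tori survive for finite $c$. The perturbation is singular: the force on a charge depends on the positions, velocities and accelerations of the others at earlier and later times, and these times depend on the solution.

More precisely, given $\omega\in\RR^\ell$, we look for motions $x(t)=q(\theta+\omega t)$, where $q$ is defined on $\TT^\ell$. This leads to a functional equation
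\begin{equation}\label{inv}
\cF(q)=0 .
\end{equation}
Changing the phase of a solution, translating it or rotating it gives another solution. If $Z$ is the matrix whose columns are the corresponding infinitesimal changes of $q$, then
\[
D\cF(q)\,Z=0
\]
for a solution. For an approximate solution the same holds up to the error.

Fontich, de la Llave and Sire \cite{FLS} showed, for symplectic maps and flows, how to obtain whiskered tori from an identity of this kind. The tangent vectors and their symplectic conjugates reduce the center part of the Newton equation to two small divisors equations. The hyperbolic part is solved by convergent integrals, with no reducibility. An additional unknown absorbs the remaining obstruction, and a vanishing lemma shows afterwards that it is negligible. We follow this strategy, whose Lagrangian version is in \cite{LGJV}.

Our equations come with no phase space, no cocycle and no symplectic form, so the reduction has to be found elsewhere. We write the Newton correction in the redundant form $v+Zw$. Up to quadratic terms, $w$ then enters the equation only through its derivative $a$ along the flow. The symmetry of $D\cF(q)$ gives a conservation law for the pair $(v,a)$. We add this law to the Newton equation, together with a counterterm, which is here a function. The resulting system has no small divisors, and so it can be solved by a Neumann series around the Coulomb problem. The small divisors appear only in one equation with constant coefficients before this step and in one after it. The vanishing lemma uses, among other symmetries, the invariance under Lorentz boosts.

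Few solutions of the Wheeler--Feynman equations have been constructed in the literature. Schild \cite{Schild} found the circular orbits of two charges, and their linearization is studied in \cite{AvB}. Two repelling charges on a line are treated in \cite{Driver,DH}. The paper \cite{BDD} obtains solutions for extended charges on bounded intervals of time.

The work closest to our question is that of Casal, Corsi and de la Llave \cite{CCL}. They construct formal quasi-periodic expansions in the delay for several equations, including a simplified model of electrodynamics, and they conjecture that many solutions of the undelayed system survive. The parameterization method has given true solutions of equations with state-dependent delays near hyperbolic quasi-periodic solutions of forced systems \cite{HL} and near limit cycles \cite{YGL}. Those results rely on hyperbolicity in the normal directions, which always fails for the tori of a Hamiltonian system. To our knowledge, no persistence theorem for KAM tori was available for the Wheeler--Feynman equations.

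The use of the symmetry of the second variation in place of canonical transformations is due to Moser \cite{Moser88} and to Salamon and Zehnder \cite{SZ}. It was extended in \cite{Llave08} to non-local problems with a scalar unknown and fixed shifts. In these papers the derivative of the parameterization is invertible. Our tori have caustics in configuration space, and this is one reason for the redundant form of the correction.

To apply the persistence theorem one needs non-degenerate tori of the Coulomb problem. We construct them in Section~\ref{sec:app}, for any number of particles, by placing each particle far from the previous ones. This regime is classical in the gravitational three-body problem \cite{JM,Fejoz,Zhao}, and so is the use of averaging to remove the degeneracy of the Kepler problem \cite{Arnold}. With charges there is also a dipole interaction, which changes the leading term of the twist.

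\section{Definitions and notations}

\subsection{Diophantine vectors}

We write $\TT^\ell=\RR^\ell/(2\pi\ZZ)^\ell$. The average of $f$ over $\TT^\ell$ is $\av f$, and $\|f\|_s$ is its $C^s$ norm, where $s$ is always an integer.

\begin{defi}
A vector $\omega\in\RR^\ell$ is Diophantine if there are $\kappa,\nu>0$ such that $|\omega\cdot k|\ge\kappa^{-1}|k|^{-\nu}$ for all $k\in\ZZ^\ell\setminus\{0\}$.
\end{defi}

We fix such a vector and put $\pa=\omega\cdot\nabla_\theta$. If $\av f=0$, Fourier series give a unique solution $\pa^{-1}f$ of $\pa u=f$ with zero average, and
\begin{equation}\label{sd}
\|\pa^{-1}f\|_s\le C_s\|f\|_{s+\sigma},\qquad \sigma=\lceil\nu\rceil+\ell+1 .
\end{equation}

\subsection{Functional spaces and delay operators}

Let $X^{s,k}$ be the Banach space of functions $u$ such that $u,\pa u,\dots,\pa^ku$ are $C^s$, with the norm $\|u\|_{s,k}=\sum_{j\le k}\|\pa^ju\|_s$. Smooth functions are dense in it. The operator $1+\pa:X^{s,1}\to X^{s,0}$ has the bounded inverse
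\begin{equation}\label{res}
(1+\pa)^{-1}f(\theta)=\int_0^\infty e^{-t}f(\theta-\omega t)\,dt .
\end{equation}

We will use the following standard inequalities, where $s\ge1$ and $0\le j\le s$ (see \cite[Appendix A]{Hormander}):
\begin{equation}\label{calc}
\begin{split}
&\|fg\|_s\le C_s(\|f\|_s\|g\|_0+\|f\|_0\|g\|_s),\qquad
\|f\|_j\le C_s\|f\|_0^{1-j/s}\|f\|_s^{j/s},\\
&\|f\circ\vp\|_s\le C_s(\|f\|_s+\|f\|_1\|D\vp\|_{s-1}),\qquad
\|D(\vp^{-1})\|_{s-1}\le C_s\|D\vp\|_{s-1}.
\end{split}
\end{equation}
In the second line the constants depend on a bound for $D\vp$. In the last inequality $\vp$ is a diffeomorphism, and the constant also depends on a bound for $(D\vp)^{-1}$.

Fix a smooth map $q_*:\TT^\ell\to\RR^n$, not identically zero. The objects below depend on a smooth map $q$ close to $q_*$ and on a small number $\ep\ge0$. They may also depend continuously on a parameter $\lambda$ in a cube, and the estimates are then uniform in $\lambda$.

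\begin{defi}
A smooth function $A$ on $\TT^\ell$ is \emph{tame} if there are $p$ and $\delta>0$ such that $\|A\|_s\le C_s\|q\|_{s+p}$ for all $s\ge0$, whenever $\|q-q_*\|_p\le\delta$ and $\ep\le\delta$.

A \emph{shift} is a map $\vp(\theta)=\theta-\ep\rho(\theta)\omega$, with $\rho$ a tame scalar function.

A \emph{delay operator of order $k$} is a finite sum of operators
\[
u\mapsto\int A_\lambda\,(\pa^ju)\circ\vp_\lambda\,d\lambda,\qquad 0\le j\le k,
\]
where the $A_\lambda$ are tame matrices and the $\vp_\lambda$ are shifts.
\end{defi}

We will increase $p$ and decrease $\delta$ finitely many times without mention. The integer $p$ never depends on $s$.

A shift is a diffeomorphism, with Jacobian $1-\ep\pa\rho$. Its inverse is the map $\theta\mapsto\theta+\ep\rho(\vp^{-1}(\theta))\omega$, which is a shift by \eqref{calc}. Also by \eqref{calc}, tameness is preserved by sums, products, derivatives, composition with shifts, and substitution into a function which is smooth near a fixed compact set containing the values. If $\vp^\lambda$ is the shift defined by $\lambda\rho$, then
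\begin{equation}\label{shift}
\pa(u\circ\vp)=(1-\ep\pa\rho)\,(\pa u)\circ\vp,\qquad
u\circ\vp-u=-\ep\rho\int_0^1(\pa u)\circ\vp^\lambda\,d\lambda .
\end{equation}

\begin{lemma}\label{lem:calc}
Let $\cT$ be a delay operator of order $k$.
\begin{enumerate}
\item For $s\ge1$ and $i=0,1$,
\[
\|\cT u\|_{s,i}\le C_s\big(\|u\|_{s,k+i}+\|q\|_{s+p}\|u\|_{1,k+i}\big).
\]
\item The formal adjoint $\cT^*$ in $L^2(\TT^\ell)$ is a delay operator of order $k$.
\item If $Z$ is a tame matrix, there is a delay operator $\cT_Z$ of order $\max(k-1,0)$ such that
\[
\cT(Zw)=(\cT Z)w+\cT_Z\,\pa w .
\]
Here $\cT Z$ is obtained by applying $\cT$ to each column of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to consider $\cT u=A\,(\pa^ju)\circ\vp$. Part (1) follows from \eqref{calc} and the first identity in \eqref{shift}. A change of variables gives
\[
\cT^*z=(-\pa)^j\Big[\Big(\frac{A^\top z}{1-\ep\pa\rho}\Big)\circ\vp^{-1}\Big],
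\]
and (2) follows by expanding the derivatives. Finally,
\[
\cT(Zw)-(\cT Z)w=A\,[(\pa^jZ)\circ\vp]\,(w\circ\vp-w)
+\sum_{i=1}^j\binom ji A\,(\pa^{j-i}Z\,\pa^iw)\circ\vp ,
\]
and the second identity in \eqref{shift} gives (3).
\end{proof}

\begin{remark}\label{rem:local}
The value of $\cT u$ at $\theta$ depends only on $u$ along an orbit segment of length $O(\ep)$ through $\theta$. Near such a segment every smooth function $a$ coincides with $\pa w$ for some smooth $w$ on $\TT^\ell$. Hence an identity between delay operators which holds for all $a=\pa w$ holds for all $a$. In particular, $\cT_Z$ is determined by $\cT$ and $Z$, and it is linear in $\cT$.
\end{remark}

\section{Setting of the problem and results}

\subsection{The equations of motion}

We consider particles $x_0,\dots,x_N$ in $\RR^3$, with masses $m_i>0$ and charges $e_i$. We put $n=3(N+1)$ and $\ep=1/c$. All the motions we consider have speeds bounded by a constant smaller than $c$, and mutual distances bounded above and bounded away from zero.

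For $i\ne j$ and each choice of sign there is a unique $\tau=\tau^\pm_{ij}(t)$ such that
\begin{equation}\label{delay}
\tau=\pm\ep\,|x_i(t)-x_j(t-\tau)| .
\end{equation}
Put $R=x_i(t)-x_j(t-\tau)$, $\hat R=R/|R|$ and $\beta=\pm\ep\dot x_j(t-\tau)$. The retarded $(+)$ and advanced $(-)$ electric fields of $j$ at the position of $i$ are
\[
{\mathbf E}^\pm_{ij}=\frac{e_j}{(1-\hat R\cdot\beta)^3}
\left[\frac{(1-|\beta|^2)(\hat R-\beta)}{|R|^2}
+\ep^2\,\frac{\hat R\times\big((\hat R-\beta)\times\ddot x_j(t-\tau)\big)}{|R|}\right],
\]
and the magnetic fields are ${\mathbf B}^\pm_{ij}=\pm\hat R\times{\mathbf E}^\pm_{ij}$. The Wheeler--Feynman equations are
\begin{equation}\label{WF}
{\mathbf F}_i[x]:=\frac{d}{dt}\frac{m_i\dot x_i}{\sqrt{1-\ep^2|\dot x_i|^2}}
-\frac{e_i}2\sum_{j\ne i}\sum_\pm\big({\mathbf E}^\pm_{ij}+\ep\,\dot x_i\times{\mathbf B}^\pm_{ij}\big)=0 .
\end{equation}
They come from the Lagrangian ${\mathbf L}=\sum_i{\mathbf L}_i$, where
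\begin{equation}\label{lagr}
{\mathbf L}_i[x]=-m_ic^2\sqrt{1-\ep^2|\dot x_i|^2}
-\frac12\sum_{j\ne i}e_ie_j\,\frac{1-\ep\,\dot x_i\cdot\beta}{|R|-R\cdot\beta}
\end{equation}
and $R,\beta$ are the retarded quantities. We use two classical facts \cite{Fokker,WF}. The first is Fokker's principle: for every compactly supported variation $u$,
\begin{equation}\label{fokker}
\int D{\mathbf L}[x]u\,dt=-\int{\mathbf F}[x]\cdot u\,dt .
\end{equation}
The second is that each ${\mathbf L}_i\,dt$ is a one-form on the $i$-th world line which is invariant under translations, rotations and Lorentz boosts of the whole system.

For $q:\TT^\ell\to\RR^n$ we define
\[
\cF(q)(\theta)={\mathbf F}[x](0),\qquad x(t)=q(\theta+\omega t).
\]
Thus \eqref{inv} says that all these curves solve \eqref{WF} for all times.

\subsection{Geometric setup}\label{sec:geom}

For $\ep=0$, equation \eqref{inv} becomes
\begin{equation}\label{coul}
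M\pa^2q+\nabla U(q)=0,\qquad U(x)=\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|},
\end{equation}
where $M$ is the diagonal matrix of the masses. A \emph{Coulomb torus} is a $C^\infty$ solution $q_*$ of \eqref{coul}, without collisions, such that $(q_*,\pa q_*)$ is an embedding. Its center of mass is constant, and we place it at the origin. We assume that its angular momentum is not zero, and we take the third axis along it.

Let $\xi_1,\xi_2$ be the infinitesimal rotations about the first two axes, acting on all the particles. Let $\mathbf 1$ be the $n\times3$ matrix of the simultaneous translations. For any $q$ we put
\begin{equation}\label{Z}
Z_1=[D_\theta q,\ \mathbf 1],\qquad Z_2=[\xi_1q,\ \xi_2q],\qquad Z=[Z_1,Z_2].
\end{equation}
Vectors in $\RR^{\ell+5}$ are split accordingly as $a=(a_1,a_2)\in\RR^{\ell+3}\times\RR^2$.

In the rest of this subsection $q=q_*$. The linearization of \eqref{coul} is
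\begin{equation}\label{var}
\pa V=A_*V,\qquad A_*=\begin{pmatrix}0&\Id\\-M^{-1}D^2U(q_*)&0\end{pmatrix}.
\end{equation}
Its evolution operator $\Phi_t(\theta)$ preserves the form $\Omega((v,y),(v',y'))=v^\top My'-y^\top Mv'$.

The columns of $\hat Z=(Z,\pa Z)$ solve \eqref{var}. The matrix $\hat Z_1$ has full rank, because the center of mass is constant. We have $\Omega(\hat Z_1,\hat Z)=0$, since a quasi-periodic torus of an exact symplectic flow is isotropic \cite[Section 4.1]{FLS}, the angular momentum is constant on it, and the total momentum vanishes on it. The antisymmetric matrix $\Omega(\hat Z_2,\hat Z_2)$ is invertible, since its off-diagonal entry is the third component of the angular momentum.

\begin{defi}\label{ND}
A Coulomb torus with non-zero angular momentum is \emph{non-degenerate} if it satisfies the following two conditions.
\begin{itemize}
\item {\sl Spectral condition.} There is a smooth splitting $\RR^{2n}=\cE^s_\theta\oplus\cE^c_\theta\oplus\cE^u_\theta$, invariant under $\Phi_t$, with $\dim\cE^c_\theta=2\ell+8$. For some $0\le\alpha'<\alpha$, the norm of $\Phi_t$ is $O(e^{-\alpha|t|})$ on $\cE^s$ for $t\ge0$ and on $\cE^u$ for $t\le0$, and it is $O(e^{\alpha'|t|})$ on $\cE^c$.
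\item {\sl Twist condition.} The average of the matrix $S$ defined in \eqref{S} below is invertible.
\end{itemize}
\end{defi}

By the spectral condition, $\cE^c$ is $\Omega$-orthogonal to $\cE^s\oplus\cE^u$. Hence it is symplectic. It contains the columns of $\hat Z$, which are bounded solutions. We can therefore choose a smooth matrix $Y$, with $\ell+3$ columns in $\cE^c$, such that
\[
\Omega(\hat Z_1,Y)=\Id,\qquad\Omega(\hat Z_2,Y)=0 .
\]
Then $[\hat Z,Y]$ is a frame of $\cE^c$. The columns of $(\pa-A_*)Y$ lie in $\cE^c$ and are $\Omega$-orthogonal to $\hat Z$. Counting dimensions, we obtain
\begin{equation}\label{S}
(\pa-A_*)Y=-\hat Z_1S
\end{equation}
for a smooth square matrix $S$. Another choice of $Y$ changes $S$ by a derivative, and does not change $\av S$.

\begin{remark}
These are the conditions of \cite{FLS}, once the eight center directions forced by translations and rotations are taken into account. The bundles $\cE^{s},\cE^u$ need not be trivial or reducible. When $\ell=3N-1$ they are zero, the torus has the largest possible dimension, and the twist condition is that of Kolmogorov; see the end of Section~\ref{sec:app}.
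\end{remark}

\subsection{Statement of the results}

\begin{thm}\label{main}
Let $q_*$ be a non-degenerate Coulomb torus with Diophantine frequency $\omega$, and let $r\ge2$. There are $s_*$ and $\delta_*>0$ with the following property. If $c\ge1/\delta_*$ and $q_0$ is a smooth map with $\|q_0-q_*\|_{s_*}\le\delta_*$, then there is $q_\infty\in C^r$ such that
\[
\cF(q_\infty)=0,\qquad\|q_\infty-q_0\|_r\le\|\cF(q_0)\|_0^{1/2}.
\]
In particular, for all large $c$ the equations \eqref{WF} have a torus of quasi-periodic solutions with frequency $\omega$, which tends to $q_*$ in $C^r$ as $c\to\infty$.
\end{thm}

Since $q_0$ may depend on $c$, the theorem also shows that the truncations of any formal solution $q_*+\ep q^{(1)}+\ep^2q^{(2)}+\cdots$ with smooth coefficients are close to true solutions.

The next result has no hypothesis on the Coulomb dynamics. We write $Q_k=e_0+\dots+e_k$ and $M_k=m_0+\dots+m_k$.

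\begin{thm}\label{atoms}
Let $N\ge2$ and assume that
\begin{align}
e_kQ_{k-1}&<0&&\text{for }1\le k\le N,\label{H1}\\
e_kM_{k-1}^2+Q_{k-1}m_k^2&\ne0&&\text{for }1\le k\le N-1.\label{H2}
\end{align}
Let $c>0$ and $r\ge2$ be arbitrary. Then, for $\omega$ in a set of Diophantine vectors of positive Lebesgue measure in $\RR^{3N-1}$, equation \eqref{inv} has a $C^r$ solution $q$ without collisions such that $(q,\pa q)$ is an embedding of $\TT^{3N-1}$.
\end{thm}

Take for instance $N$ electrons of mass $m$ and charge $-1$, and a nucleus of charge $e_0\ge N$ and mass $m_0>m\sqrt{e_0}$. Then \eqref{H1} and \eqref{H2} hold. So the theorem applies, with the physical masses, to helium and to all heavier neutral atoms.

\begin{remark}
We indicate the limits of these results. The speeds in our solutions are small compared with $c$. The threshold in Theorem~\ref{main} depends on $r$, and we do not prove that the tori are $C^\infty$. Tori with elliptic normal directions are not considered.
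\end{remark}

\section{The linearized operator $D\cF(q)$}

We fix $q_*$ as in Theorem~\ref{main}. For a smooth $q$ near $q_*$ we write
\[
E=\cF(q),\qquad\cL=D\cF(q),
\]
and $Z$ is given by \eqref{Z}. This section is devoted to the following result.

\begin{lemma}\label{step}
There is $p$ such that, for each $\bar s\ge p$, there are $\delta,C>0$ with the following property. If $\ep\le\delta$ and $\|q-q_*\|_p\le\delta$, then there is $\Delta\in C^{\bar s}$ such that
\begin{align}
\|\Delta\|_s&\le C\big(\|E\|_{s+p}+\|q\|_{s+p}\|E\|_p\big),\qquad 1\le s\le\bar s,\label{est1}\\
\|E+\cL\Delta\|_0&\le C\|E\|_p^2 .\label{est2}
\end{align}
\end{lemma}

The proof has three parts:
\begin{itemize}
\item We derive exact identities for $\cL$ from the action and its symmetries.
\item We solve an extended linear system which has no small divisors.
\item We use the identities to show that the terms added in the extended system are quadratic in $E$.
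\end{itemize}
We first record the form of $\cL$.

\begin{lemma}\label{lem:form}
The function $E$ is tame, and $\|E\|_0\le C(\ep+\|q-q_*\|_2)$. There is a delay operator $\cT$ of order $2$ such that
\begin{equation}\label{form}
\cL=M\pa^2+D^2U(q)+\ep\cT .
\end{equation}
If $q$ and $q+u$ are close to $q_*$ in $C^4$, then
\begin{equation}\label{taylor}
\|\cL u\|_0\le C\|u\|_2,\qquad\|\cF(q+u)-\cF(q)-\cL u\|_0\le C\|u\|_3^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write a delay \eqref{delay} as $\ep\rho$, so that
\[
\rho=g(\theta,\rho):=\pm|q_i(\theta)-q_j(\theta-\ep\rho\,\omega)|.
\]
For $\rho$ in a large fixed interval, $g$ is smooth and $\pa_\rho g=O(\ep)$. The last inequality in \eqref{calc}, applied to $(\theta,\rho)\mapsto(\theta,\rho-g)$, shows that the solution $\rho(\theta)$ is tame. So each delay defines a shift $\vp$.

By \eqref{WF}, $E$ is a smooth function of $\ep$, of $\pa^kq$ and of the $(\pa^kq)\circ\vp$, $k\le2$. For $\ep=0$ this function involves no shifted velocity or acceleration, and it reduces to \eqref{coul} when the shifts are the identity. The claims on $E$ follow.

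When $q$ varies in the direction $u$, the variation of $(\pa^kq)\circ\vp$ is
\begin{equation}\label{varshift}
(\pa^ku)\circ\vp-\ep\,\rho'\,(\pa^{k+1}q)\circ\vp,\qquad
\rho'=\frac{\pm\hat R\cdot(u_i-u_j\circ\vp)}{1-\hat R\cdot\beta}.
\end{equation}
Hence $\cL$ is a delay operator of order $2$. Its coefficients are smooth functions of $\ep$, $\pa^kq$ and $(\pa^kq)\circ\vp$, $k\le3$. In these coefficients we replace $\ep$ by $0$ and the shifts by the identity. By \eqref{shift}, this changes them by $\ep$ times tame functions. The only shifted values of $u$ which remain are the $u\circ\vp$, without derivatives. Applying \eqref{shift} to them gives \eqref{form}.

Differentiating \eqref{varshift} once more, we see that $D^2\cF(q)(u,u)$ involves at most four derivatives of $q$ and three of $u$. This gives \eqref{taylor}.
\end{proof}

\subsection{Geometric considerations}

\subsubsection{The averaged action}

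We will need to vary the frequency and to add a drift. For $\omega'$ near $\omega$ and small $V\in\RR^3$, consider the world lines
\begin{equation}\label{drift}
x_i(t)=q_i(\theta+\omega't)+Vt .
\end{equation}
By translation invariance, ${\mathbf F}[x](t)$ and ${\mathbf L}[x](t)$ are functions of $\theta+\omega't$. We call the first one $\cF(q,\omega',V)$, and we call $\cA(q,\omega',V)$ the average of the second one.

Let $\chi$ be a smooth compactly supported function with integral $1$. We apply \eqref{fokker} to the variation $\chi(t/T)u(\theta+\omega't)$, average over $\theta$, divide by $T$ and let $T\to\infty$. Since the delays are bounded, we obtain
\begin{equation}\label{grad}
D_q\cA(q,\omega',V)\,u=-\av{\cF(q,\omega',V)\cdot u}.
\end{equation}
So $-\cL$ is a Hessian, and $\cL^*=\cL$.

The function $\cA$ is invariant under changes of phase, under translations of $q$, and under simultaneous rotations of $q$ and $V$. Therefore
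\begin{equation}\label{noether}
\av{Z_1^\top\cF(q,\omega',V)}=0,\qquad
\av{\xi_jq\cdot\cF(q,\omega',V)}=\nabla_V\cA(q,\omega',V)\cdot\xi_jV .
\end{equation}
The map $\cF$ is equivariant under the same transformations. For $\omega'=\omega$ and $V=0$ we thus have
\begin{equation}\label{LZ}
\av{Z^\top E}=0,\qquad\cL Z=[D_\theta E,\ 0,\ \xi_1E,\ \xi_2E].
\end{equation}

\subsubsection{A conservation law}

We apply part (3) of Lemma~\ref{lem:calc} twice, and define
\[
\cC=\cL_Z,\qquad\cD=(\cC^*)_Z,\qquad\Theta=\cC^*Z .
\]
The operators $\cC$ and $\cC^*$ have order $1$, the operator $\cD$ has order $0$, and $\Theta$ is a tame square matrix of size $\ell+5$. By definition,
\begin{equation}\label{CD}
\cL(Zw)=(\cL Z)w+\cC\pa w,\qquad\cC^*(Zw)=\Theta w+\cD\pa w .
\end{equation}
For $\ep=0$ one finds
\begin{equation}\label{C0}
\begin{gathered}
\cC a=MZ\pa a+2M(\pa Z)a,\qquad\cC^*v=(\pa Z)^\top Mv-Z^\top M\pa v,\\
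\cD a=-Z^\top MZa,\qquad\Theta=-\Omega(\hat Z,\hat Z).
\end{gathered}
\end{equation}
So $\cC^*$ replaces the symplectic product with $\hat Z$.

\begin{lemma}\label{lem:green}
We have $\pa\Theta=(\cL Z)^\top Z-Z^\top\cL Z$. For all $v\in X^{1,2}$ and $a\in X^{1,1}$,
\begin{equation}\label{green}
Z^\top(\cL v+\cC a)+\pa(\cC^*v+\cD a)=(\cL Z)^\top v-\Theta a .
\end{equation}
\end{lemma}

\begin{proof}
By density we may take $v$ and $a$ smooth. Since $\cL^*=\cL$, the adjoint of the first identity in \eqref{CD} is
\begin{equation}\label{green0}
Z^\top\cL v+\pa\,\cC^*v=(\cL Z)^\top v .
\end{equation}
Taking for $v$ the columns of $Z$ gives the formula for $\pa\Theta$. Now take $v=Zw$ and use \eqref{CD}. The terms with $w$ undifferentiated cancel, by the formula for $\pa\Theta$. What remains is
\[
Z^\top\cC a+\pa\,\cD a=-\Theta a
\]
for $a=\pa w$. By Remark~\ref{rem:local} this holds for all $a$. Adding it to \eqref{green0} gives \eqref{green}.
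\end{proof}

\subsubsection{Vanishing lemma}

Let $\Theta_1$ be the matrix of the first $\ell+3$ rows of $\Theta$, and $\Theta_2$ that of the last two. Let $\Theta_{22}$ be the lower right $2\times2$ block. The next lemma plays the role of the approximate isotropy of the torus.

\begin{lemma}\label{lem:van}
We have $\|\Theta-\av\Theta\|_0+\|\Theta_1\|_0\le C\|E\|_p$. The matrix $\av{\Theta_{22}}$ has a uniformly bounded inverse.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:green} and \eqref{LZ}, $\|\pa\Theta\|_\sigma\le C\|E\|_{\sigma+1}$. Then \eqref{sd} bounds $\Theta-\av\Theta$. By \eqref{form} and \eqref{C0}, $\Theta_{22}$ is close to the constant invertible matrix $-\Omega(\hat Z_2,\hat Z_2)$ of Section~\ref{sec:geom}. It remains to bound $\av{\Theta_1}$.

Let $Z^j$ be the columns of $Z$, and let $\mathbf e_i$ be the constant functions given by the basis of $\RR^{\ell+5}$. Then $\av{\Theta_{ij}}=\av{\cC\mathbf e_i\cdot Z^j}$. Fix $\theta$, and choose $w$ with $w(\theta+\omega t)=t\,\mathbf e_i$ along the orbit segment of Remark~\ref{rem:local}. By \eqref{CD}, $\cC\mathbf e_i(\theta)=\cL(Zw)(\theta)$. This is the derivative of ${\mathbf F}[x](0)$ in the direction $t\mapsto tZ^i(\theta+\omega t)$.

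For $i\le\ell+3$, that direction is the derivative of \eqref{drift} with respect to the $i$-th component of $(\omega',V)$. Hence $\cC\mathbf e_i$ is the corresponding derivative of $\cF(q,\omega',V)$ at $(\omega,0)$. We now differentiate \eqref{noether}. All the entries of $\av{\Theta_1}$ vanish, except those which pair a translation with a rotation. These are bounded by the length of
\[
P=\nabla_V\cA(q,\omega,0).
\]

To estimate $P$, apply a Lorentz boost of velocity $V$ to the world lines $q_i(\theta+\omega t)$. Let $\gamma=(1-\ep^2|V|^2)^{-1/2}$, and let $B_V$ be the contraction by $1/\gamma$ in the direction of $V$. The boost is
\[
t'=\gamma(t+\ep^2V\cdot x),\qquad x'=Vt'+B_Vx .
\]
The new world lines have the form \eqref{drift}, with frequency $\omega/\gamma$ and with the map $q^V$ defined by
\[
q_i^V\big(\theta+\ep^2(V\cdot q_i(\theta))\,\omega\big)=B_Vq_i(\theta).
\]
The forms ${\mathbf L}_i\,dt$ are invariant, and $t'=\gamma t+O(1)$ on each world line. Taking time averages, we get
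\[
\cA(q^V,\omega/\gamma,V)=\gamma^{-1}\cA(q,\omega,0).
\]
We differentiate at $V=0$, using \eqref{grad} and $q_i^V=q_i-\ep^2(V\cdot q_i)\pa q_i+O(|V|^2)$. The result is
\[
P=-\ep^2\sum_i\av{(E_i\cdot\pa q_i)\,q_i},
\]
so that $|P|\le C\|E\|_0$.
\end{proof}

\subsection{Solving the extended system}

We would like to prescribe both $f=\cL v+\cC a$ and $b=(\cC^*v+\cD a)_1$. When $E=0$, \eqref{green} forces $Z_1^\top f+\pa b=0$. We remove this constraint by a counterterm $\eta:\TT^\ell\to\RR^{\ell+3}$.

The matrix $K=Z_1^\top Z_1+(\pa Z_1)^\top\pa Z_1$ is invertible, because $\hat Z_1$ has full rank. We put
\[
\cN'\eta=Z_1K^{-1}\eta-\pa\big((\pa Z_1)K^{-1}\eta\big),\qquad
\cN''\eta=Z_1^\top(\pa Z_1)K^{-1}\eta+\eta .
\]
By the Leibniz rule,
\begin{equation}\label{N}
Z_1^\top\cN'\eta+\pa\,\cN''\eta=(1+\pa)\eta .
\end{equation}
The extended operator is
\[
\cB(v,a,\eta)=\big(\cL v+\cC a+\cN'\eta,\ \ (\cC^*v+\cD a)_1+\cN''\eta\big).
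\]
By Lemma~\ref{lem:calc} it maps $\cX_s=X^{s,2}\times X^{s,1}\times X^{s,1}$ to $\cY_s=X^{s,0}\times X^{s,1}$. We write $\cB_*$ for this operator when $\ep=0$ and $q=q_*$.

\begin{pro}\label{pro:B0}
The operator $\cB_*$ has a right inverse $\cR_*$ which is bounded from $\cY_s$ to $\cX_s$ for every $s$. If $b$ is constant, the component $a$ of $\cR_*(0,b)$ is $(-Sb,0)$.
\end{pro}

\begin{proof}
Given $(f,b)\in\cY_s$, put $\eta=(1+\pa)^{-1}(Z_1^\top f+\pa b)\in X^{s,1}$ and subtract $(\cN'\eta,\cN''\eta)$ from $(f,b)$. By \eqref{N}, we are reduced to solving
\begin{equation}\label{red}
\cL v+\cC a=f,\qquad(\cC^*v+\cD a)_1=b,\qquad\text{when }Z_1^\top f+\pa b=0 .
\end{equation}
Set $V=(v,\pa v+Za)$ and $F=(0,M^{-1}f)$. By \eqref{C0}, the system \eqref{red} is equivalent to
\begin{equation}\label{first}
(\pa-A_*)V+\hat Za=F,\qquad\Omega(\hat Z_1,V)=-b .
\end{equation}
Let $\Pi^s,\Pi^c,\Pi^u$ be the projections of the splitting in Definition~\ref{ND}.

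{\sl Hyperbolic directions.} The function
\[
V^h(\theta)=\int_0^\infty(\Phi_t\Pi^sF)(\theta-\omega t)\,dt-\int_{-\infty}^0(\Phi_t\Pi^uF)(\theta-\omega t)\,dt
\]
solves $(\pa-A_*)V^h=(\Pi^s+\Pi^u)F$. Write $\Phi_t\Pi^s$ as a product of translates of $\Phi_1\Pi^s$ and one shorter factor. The Leibniz rule shows that its derivatives of order $j$ are $O((1+t)^je^{-\alpha t})$. The same holds for $\Pi^u$ and negative times. So $F\mapsto V^h$ is bounded on $C^s$. By the equation, it is bounded from $C^s$ to $X^{s,1}$.

{\sl Center directions.} Since $\Omega(\hat Z_1,F)=Z_1^\top f=-\pa b$, we have
\[
\Pi^cF=-Y\pa b+\hat Zh,
\]
where $h$ is a fixed smooth matrix times $f$. We put
\[
g=(1+\pa)^{-1}h,\qquad V=V^h-Yb+\hat Zg,\qquad a=g-(Sb,0).
\]
Using \eqref{S} and $(\pa-A_*)\hat Z=0$, we get
\[
(\pa-A_*)(-Yb+\hat Zg)+\hat Za=\hat Z_1Sb-Y\pa b+\hat Z(\pa g+g)-\hat Z_1Sb=\Pi^cF .
\]
Also $\Omega(\hat Z_1,V)=-b$, so \eqref{first} holds.

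Both $V=(v,y)$ and $a$ are bounded in $X^{s,1}$. The first row of \eqref{first} reads $\pa v=y-Za$, so $v$ is bounded in $X^{s,2}$. If $f=0$ and $b$ is constant, then $\eta=0$ and $g=0$, which gives the last claim.
\end{proof}

\begin{pro}\label{pro:B}
For every $\bar s$ there are $\delta,C>0$ such that, if $\ep\le\delta$ and $\|q-q_*\|_p\le\delta$, the following holds. For each $y=(f,b)\in\cY_{\bar s}$ there are a constant $\bar b\in\RR^{\ell+3}$ and $(v,a,\eta)\in\cX_{\bar s}$ such that
\[
\cB(v,a,\eta)=(f,b+\bar b),\qquad\av{a_1}=0,
\]
and
\begin{equation}\label{estB}
\|(v,a,\eta)\|_{\cX_s}\le C\big(\|y\|_{\cY_s}+\|q\|_{s+p}\|y\|_{\cY_1}\big),\qquad1\le s\le\bar s .
\end{equation}
\end{pro}

\begin{proof}
By \eqref{form} and Remark~\ref{rem:local}, the operators $\cL,\cC,\cC^*,\cD$ differ from their expressions for $\ep=0$ by $\ep$ times delay operators of orders $2,1,1,0$. Those expressions, as well as $\cN'$ and $\cN''$, are differential operators in $\pa$. Their coefficients are smooth functions of finitely many derivatives of $q$.

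Let $\mathcal P=(\cB_*-\cB)\cR_*$. Lemma~\ref{lem:calc} and the product inequality in \eqref{calc} give
\[
\|\mathcal Py\|_{\cY_1}\le C\delta\|y\|_{\cY_1},\qquad
\|\mathcal Py\|_{\cY_s}\le C_s\delta\|y\|_{\cY_s}+C_s\|q\|_{s+p}\|y\|_{\cY_1}.
\]
Choose $\delta$ so that $C\delta$ and $C_s\delta$, $s\le\bar s$, are at most $1/2$. By induction,
\[
\|\mathcal P^ky\|_{\cY_s}\le2^{-k}\|y\|_{\cY_s}+k2^{1-k}C_s\|q\|_{s+p}\|y\|_{\cY_1}.
\]
Thus $\cR=\cR_*\sum_{k\ge0}\mathcal P^k$ is a right inverse of $\cB$ which satisfies \eqref{estB}. Moreover $\cR-\cR_*$ has norm $O(\delta)$ from $\cY_1$ to $\cX_1$.

The linear map which sends $\bar b$ to the average of the component $a_1$ of $\cR(0,\bar b)$ is therefore $-\av S+O(\delta)$. It is invertible by the twist condition. So there is $\bar b$, with $|\bar b|\le C\|y\|_{\cY_1}$, such that $\cR(f,b+\bar b)$ has $\av{a_1}=0$.
\end{proof}

\subsection{Approximate solvability of the Newton equation}

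\begin{proof}[Proof of Lemma~\ref{step}]
By \eqref{LZ} we can define $b=\pa^{-1}(Z_1^\top E)$. We apply Proposition~\ref{pro:B}, with $\bar s+\sigma$ in place of $\bar s$, to $(-E,b)$. We obtain $v,a,\eta,\bar b$ with $\av{a_1}=0$ and
\begin{equation}\label{sys}
\cL v+\cC a=-E-\cN'\eta,\qquad(\cC^*v+\cD a)_1=b+\bar b-\cN''\eta .
\end{equation}
We put
\[
w=\pa^{-1}(a-\av a),\qquad\Delta=v+Zw .
\]
Estimate \eqref{est1} follows from \eqref{sd}, \eqref{estB} and \eqref{calc}. The same inequalities give
\begin{equation}\label{low}
\|v\|_0+\|a\|_0+\|w\|_0\le C\|E\|_p .
\end{equation}
By \eqref{CD} and \eqref{sys},
\begin{equation}\label{rest}
E+\cL\Delta=(\cL Z)w-\cN'\eta-\cC\av a .
\end{equation}
The first term is $O(\|E\|_p^2)$ by \eqref{LZ} and \eqref{low}.

For the second term, insert \eqref{sys} in the first $\ell+3$ rows of \eqref{green}. The terms $-Z_1^\top E$ and $\pa b$ cancel, and \eqref{N} leaves
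\[
(1+\pa)\eta=\Theta_1a-(\cL Z_1)^\top v .
\]
By Lemma~\ref{lem:van}, \eqref{LZ} and \eqref{low}, the right-hand side is $O(\|E\|_p^2)$ in $C^0$. By \eqref{res}, so are $\eta$ and $\pa\eta$, and hence so is $\cN'\eta$.

For the third term, average the last two rows of \eqref{green}. Since $\av{Z_2^\top E}=0$ and $\av{a_1}=0$, we get
\[
\av{\Theta_{22}}\av{a_2}=\av{Z_2^\top\cN'\eta}+\av{(\cL Z_2)^\top v}-\av{(\Theta_2-\av{\Theta_2})a}.
\]
Lemma~\ref{lem:van} now gives $|\av a|\le C\|E\|_p^2$. Together with \eqref{rest}, this proves \eqref{est2}.
\end{proof}

\section{Iteration of the Newton step and convergence}

We now prove Theorem~\ref{main} by the Nash--Moser scheme with an approximate inverse \cite{Moser66,Zehnder}. We give the details because Lemma~\ref{step} holds only in a finite range of norms.

We increase $p$ so that $p\ge\max(r,4)$ and $\|\cF(q)\|_s\le C_s\|q\|_{s+p}$. We take $\bar s=20p^2$ and $s_*=\bar s+2p$, and we let $\delta$ be given by Lemma~\ref{step}. Let $\mathcal S_t$, $t\ge1$, be the usual smoothing operators, which satisfy
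\[
\|\mathcal S_tu\|_{s+j}\le Ct^j\|u\|_s,\qquad\|u-\mathcal S_tu\|_2\le Ct^{2-\bar s}\|u\|_{\bar s}.
\]

We may assume that $E_0=\cF(q_0)$ is not zero. Put $t_0=\|E_0\|_0^{-1/(5p)}$ and $t_{k+1}=t_k^{3/2}$. By Lemma~\ref{lem:form}, $t_0$ is as large as we wish if $\delta_*$ is small. We define
\[
q_{k+1}=q_k+\mathcal S_{t_k}\Delta_k,\qquad E_k=\cF(q_k),
\]
where $\Delta_k$ is given by Lemma~\ref{step} at $q_k$. In this section the subscript of $q$ is the index of the iteration. All the $q_k$ are smooth.

\begin{lemma}\label{lem:iter}
If $\delta_*$ is small, then for all $k$
\begin{equation}\label{ind}
\|q_k-q_*\|_{2p}\le\delta,\qquad\|q_k\|_{s_*}\le t_k^{5p},\qquad\|E_k\|_0\le t_k^{-5p},
\end{equation}
and $\|q_{k+1}-q_k\|_p\le Ct_k^{1-5p}$.
\end{lemma}

\begin{proof}
The bounds \eqref{ind} hold for $k=0$. Assume them up to the index $k$, and write $t=t_k$. We have $\|E_k\|_{\bar s+p}\le Ct^{5p}$. Since $10p\cdot2p\le\bar s+p$, interpolation gives $\|E_k\|_{2p}\le Ct^{1-5p}$. By \eqref{est1},
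\[
\|\Delta_k\|_p\le Ct^{1-5p},\qquad\|\Delta_k\|_{\bar s}\le Ct^{5p}.
\]
This gives the bound on $\|q_{k+1}-q_k\|_p$, and also $\|q_{k+1}-q_k\|_{2p}\le Ct^{1-4p}$. The sum of these increments is less than $\delta/2$ if $t_0$ is large. So the first bound in \eqref{ind} holds for $k+1$ if $\delta_*\le\delta/2$.

Next, $\|q_{k+1}\|_{s_*}\le t^{5p}+Ct^{7p}\le t^{15p/2}$. Finally, by \eqref{est2} and \eqref{taylor},
\begin{align*}
\|E_{k+1}\|_0&\le\|E_k+\cL\Delta_k\|_0+C\|\Delta_k-\mathcal S_t\Delta_k\|_2+C\|\mathcal S_t\Delta_k\|_3^2\\
&\le Ct^{2-10p}+Ct^{2+5p-\bar s}\le t^{-15p/2}.
\end{align*}
The constants do not depend on $k$, so the induction closes for large $t_0$.
\end{proof}

It follows that $q_k$ converges in $C^p$ to a map $q_\infty$, with
\[
\|q_\infty-q_0\|_r\le Ct_0^{1-5p}\le\|E_0\|_0^{1/2}.
\]
Since $\cF$ is continuous from $C^2$ to $C^0$, we have $\cF(q_\infty)=0$. The last assertion of the theorem is the case $q_0=q_*$, in which $\|E_0\|_0=O(\ep)$. This proves Theorem~\ref{main}.\qed

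\section{Applications: classical atoms}\label{sec:app}

To prove Theorem~\ref{atoms} we construct non-degenerate Coulomb tori of dimension $3N-1$. Until the last subsection we deal only with the Coulomb problem, and the notation is independent of the previous two sections.

\subsection{Some preliminaries}

We use Kolmogorov's theorem in the following form.

\begin{pro}\label{kolm}
For each $\ell$ there is $B$ such that the following holds for small $\rho$. Let $h(I)$ and $f(I,\theta)$ be real analytic for $|I-I_0|<\rho$, $|{\rm Im}\,\theta|<\rho$, with
\[
|h|\le1/\rho,\qquad|D^2h(I_0)^{-1}|\le1/\rho,\qquad|f|\le\rho^B .
\]
Then, for $\omega$ in a set of Diophantine vectors of positive measure, there is a real analytic canonical map from a neighborhood of $\{0\}\times\TT^\ell$ into this domain which takes $h+f$ to
\begin{equation}\label{KNF}
{\rm const}+\omega\cdot I+\tfrac12\,I\cdot S_0(\theta)I+O(|I|^3),\qquad\det\av{S_0}\ne0 .
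\end{equation}
If $f$ does not depend on one of the angles, the map commutes with the translations of that angle.
\end{pro}

Indeed, the smallness conditions in Kolmogorov's theorem \cite{Kolmogorov,BGGS} are powers of the data; see also \cite[Section 7.3]{FLS}. The image under $\nabla h$ of a small ball about $I_0$ contains a ball whose radius is a power of $\rho$. Half of the points of the latter are Diophantine, with $\nu=\ell$ and $\kappa$ a negative power of $\rho$. The last assertion holds because each step of Kolmogorov's iteration has this property.

Consider now a Hamiltonian action of the rotation group with angular momentum $\bC\ne0$. We call canonical coordinates $(z,\Gamma,\gamma,C_3,\zeta)$ \emph{nodal} if:
\begin{itemize}
\item $z$ and $\Gamma=|\bC|$ are invariant under rotations;
\item $C_3$ is the third component of $\bC$, and $\zeta$ is the longitude of the node, that is, of the cross product of the third axis with $\bC$;
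\item $\gamma$ is the angle from the node to a unit vector orthogonal to $\bC$ which rotates with the system.
\end{itemize}
An invariant function depends only on $z$ and $\Gamma$. The Delaunay coordinates of the Kepler problem are nodal.

We will use Deprit's elimination of the node \cite{Deprit}. Take two systems with nodal coordinates $(z,\Gamma,\gamma,\dots)$ and $(z',\Gamma',\gamma',\dots)$, whose angular momenta $\bC,\bC'$ are not parallel. Measure $\gamma$ and $\gamma'$ from the mutual node $\bC\times\bC'$. Then $(z,z',\Gamma,\gamma,\Gamma',\gamma')$ are the invariant variables of a nodal system for the product. The total angular momentum is $\bT=\bC+\bC'$, and the angle $\psi$ conjugate to $|\bT|$ locates the mutual node.

\subsection{Non-degenerate tori of the Coulomb problem}

Let $H_k$ be the Coulomb Hamiltonian of the particles $0,\dots,k$, with their center of mass removed. Let $y_i$ be their positions relative to that center. Given a torus in this phase space and a unit vector $\bn$, the mean quadrupole is
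\[
\cQ(\bn)=\sum_ie_i\av{|y_i|^2-3(y_i\cdot\bn)^2}.
\]

\begin{pro}\label{hier}
Assume \eqref{H1} and \eqref{H2}, and let $2\le k\le N$. For $\omega$ in a set of Diophantine vectors of positive measure in $\RR^{3k-1}$, there are analytic nodal coordinates, on a region without collisions, in which $H_k$ has the form \eqref{KNF}. Here $z=(I',\theta')$, $I=(I',\Gamma-\Gamma_0)$ and $\theta=(\theta',\gamma)$. If $k<N$, the torus $I=0$ has $\cQ(\bC/\Gamma)\ne0$.
\end{pro}

\begin{proof}
We argue by induction on $k$. The particles $0,\dots,k-1$ form the inner system, and $y_i,\bC,\Gamma,\cQ$ now refer to it. We fix a large integer $K$, and then a small $\delta>0$. All the changes of variables below are analytic, canonical and commute with rotations. There are finitely many of them, and each may shrink the domain slightly. Terms $O(\delta^K)$ are left aside until Step 5.

If $k=2$, the inner system is an attracting Kepler problem by \eqref{H1}. We let $I=\Lambda$ be its first Delaunay action and $\theta$ its mean anomaly, so that $H_1=h(\Lambda)$ with $h''\ne0$. We work in a compact part of $0<\Gamma<\Lambda$.

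If $k\ge3$, we take a torus given by the induction hypothesis. Finitely many Birkhoff steps give $H_{k-1}=h(I)+O(|I|^K)$, with $D^2h(0)$ invertible. We work in $|I|\le\delta$.

\smallskip
{\bf Step 1. Averaging over the inner motion.}
Write the position of particle $k$ relative to the inner center of mass as $\delta^{-2}x$, and the conjugate momentum as $\delta\,p$. The Poisson bracket becomes $\{\,,\}_{\rm in}+\delta\{\,,\}_{\rm out}$, where the second bracket is the standard one in $(x,p)$. Let $\mu$ be the reduced mass and $\hat x=x/|x|$. The multipole expansion gives
\begin{gather*}
H_k=h(I)+\delta^2\Big(\frac{|p|^2}{2\mu}+\frac{e_kQ_{k-1}}{|x|}\Big)+\delta^4W_1+\delta^6W_2+O(\delta^8),\\
W_1=e_k\sum_ie_i\frac{y_i\cdot\hat x}{|x|^2},\qquad
W_2=e_k\sum_ie_i\frac{3(y_i\cdot\hat x)^2-|y_i|^2}{2|x|^3}.
\end{gather*}
By \eqref{H1}, the term in parentheses is an attracting Kepler Hamiltonian. In its Delaunay variables $(L,l,G,g,\dots)$ it equals $-\kappa_0/(2L^2)$, with $\kappa_0>0$. We work in a compact part of $0<G<L$, and we write $\bG=x\times p=G\bn$.

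We remove the dependence on $\theta$ from the terms of order $\delta^4,\dots,\delta^{K-1}$ by Lie transformations. For $k\ge3$ the homological equations are solved modulo $O(|I|^K)$ by expanding in $I$, which is possible because $\nabla h(0)$ is Diophantine. The generating functions are $O(\delta^4)$, and their brackets with the terms other than $h$ are $O(\delta^7)$. So, up to order $\delta^6$, the effect is to replace $W_1$ and $W_2$ by their averages.

The average of $W_1$ is $W=\bD\cdot\hat x/|x|^2$, where $\bD=e_k\sum e_i\av{y_i}$. If $k\ge3$, the average includes the rotations about $\bC$, so $\bD=\beta(I)\bC$ for some function $\beta$. If $k=2$, let $\bA$ be the Runge--Lenz vector, normalized by $|\bA|^2=\Lambda^2-\Gamma^2$. The mean of $y_1-y_0$ is a non-zero multiple of $\bA$, with a factor depending on $\Lambda$, and $e_1m_0-e_0m_1\ne0$ by \eqref{H1}. So $\bD=\beta(\Lambda)\bA$ with $\beta\ne0$. In both cases $\beta$ commutes with $\bC$ and $\bD$, and for fixed vectors $u,w$
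\begin{equation}\label{so4}
\{\bD\cdot u,\bD\cdot w\}_{\rm in}=\beta^2\,\bC\cdot(u\times w),\qquad
\{\bC\cdot u,\bD\cdot w\}_{\rm in}=\bD\cdot(u\times w).
\end{equation}

\smallskip
{\bf Step 2. Averaging over the outer motion.}
Put $\mathbf t=\bn\times\hat x$ and $\chi=-\mu\,\bD\cdot\mathbf t/G$. Along the outer Kepler flow $\hat x$ turns about $\bn$ with angular velocity $G/(\mu|x|^2)$. So the derivative of $\chi$ along this flow is $W$. The Lie transformation generated by $\delta\chi$ therefore replaces $\delta^4W$ by
\[
\tfrac12\delta^5\{W,\chi\}_{\rm in}+\tfrac12\delta^6\{W,\chi\}_{\rm out}
+\tfrac13\delta^6\{\{W,\chi\}_{\rm in},\chi\}_{\rm in}+O(\delta^7).
\]
We compute the brackets from \eqref{so4}, from $\{\hat x,\bG\cdot u\}_{\rm out}=u\times\hat x$ and from $\chi=-\mu\,\bG\cdot(\hat x\times\bD)/G^2$:
\[
\{W,\chi\}_{\rm in}=-\frac{\mu\beta^2\,\bC\cdot\bn}{G|x|^2},\qquad
\{W,\chi\}_{\rm out}=-\frac{\mu\big((\bD\cdot\bn)^2-(\bD\cdot\mathbf t)^2\big)}{G^2|x|^2}.
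\]
The double bracket equals $-\mu^2\beta^2G^{-2}W$, and so it has zero average over $l$.

We now remove the dependence on $l$ from the terms of order $\delta^5,\dots,\delta^{K-1}$. The outer frequency is of order $\delta^3$. A term of order $\delta^j$ thus needs a generating function of order $\delta^{j-3}$, and produces corrections of order $\delta^{j+2}$.

The averages are computed by noting that $dl/|x|^2$ is a constant multiple of the differential of the polar angle. The mean of $|x|^{-2}$ is $\mu\kappa_0/(L^3G)$. The mean of $\hat x\hat x^\top|x|^{-3}$ is a positive constant times $(\Id-\bn\bn^\top)/(L^3G^3)$. We obtain a Hamiltonian independent of $\theta$ and $l$,
\begin{equation}\label{secular}
h(I)-\frac{\delta^2\kappa_0}{2L^2}-\delta^5\,\frac{c_1\beta^2\,\bC\cdot\bn}{L^3G^2}
+\delta^6\,\frac{c_1\big(|\bD|^2-3(\bD\cdot\bn)^2\big)+c_2\cQ(\bn)}{2L^3G^3}+O(\delta^7),
\end{equation}
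with constants $c_1=\mu^2\kappa_0/2$ and $c_2\ne0$.

Next we eliminate the node. The total angular momentum is $\bT=\bC+\bG/\delta$. Put
\[
T=\delta|\bT|,\qquad J=(T-G)/\delta .
\]
Then $(T/\delta,\psi+g)$ and $(J,-g)$ are canonical pairs, and the Hamiltonian does not depend on $\psi+g$. By the law of cosines,
\begin{equation}\label{cosines}
G=T-\delta J,\qquad\bC\cdot\bn=J+\delta\,\frac{J^2-\Gamma^2}{2G}.
\end{equation}
We work where $|J|<\Gamma$ and $0<T<L$. There the Hamiltonian is analytic in the new variables and in $\delta$.

\smallskip
{\bf Step 3. The twist for $k\ge3$.}
The quadratic form $\cQ$ is traceless and symmetric about $\bC$. Hence
\[
\cQ(\bn)=\tfrac12\cQ(\bC/\Gamma)\big(3(\bC\cdot\bn)^2/\Gamma^2-1\big),
\]
and $\cQ(\bC/\Gamma)\ne0$ at $I=0$ by the induction hypothesis. For $|I|\le\delta$, the terms of \eqref{secular} after the first two have the form $\delta^j(F(L,J,T)+O(\delta))$. The error is analytic in $I/\delta$ and in the other variables. Up to a non-zero constant factor,
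\[
j=5,\quad F=\frac{J}{L^3T^2}\quad\text{if }\beta(0)\ne0;\qquad
j=6,\quad F=\frac{3J^2-\Gamma_0^2}{L^3T^3}\quad\text{if }\beta(0)=0 .
\]
The Hessian determinants of these functions with respect to $(J,T)$ are
\[
-\frac{4}{L^6T^6}\qquad\text{and}\qquad-\frac{108J^2+72\Gamma_0^2}{L^6T^8},
\]
and they do not vanish. We take $0<J<\Gamma_0$, so that $\pa_JF\ne0$. The only angle left in the Hamiltonian is $g$, so it is integrable. Passing to action-angle variables changes $J$ by $O(\delta)$ and preserves the form $\delta^j(F+O(\delta))$.

\smallskip
{\bf Step 4. The twist for $k=2$.}
Now $\beta\ne0$, and the term of order $\delta^5$ is the first function $F$ of Step 3, times a non-zero function of $\Lambda$. There is one more degree of freedom, $(\Gamma,\gamma)$, which appears at order $\delta^6$.

On a Kepler ellipse with semi-major axis $a_0$, the mean of $yy^\top$, $y=y_1-y_0$, is
\[
\frac{a_0^2}{2\Lambda^2}\big(\Gamma^2\Id+5\bA\bA^\top-\bC\bC^\top\big).
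\]
Therefore
\[
\cQ(\bn)=\frac{e_1m_0^2+e_0m_1^2}{M_1^2}\,\frac{a_0^2}{2\Lambda^2}
\big(6|\bA|^2-15(\bA\cdot\bn)^2+3(\bC\cdot\bn)^2-\Lambda^2\big),
\]
and the first factor is not zero by \eqref{H2}.

We insert \eqref{cosines} in \eqref{secular}. Apart from a function of $(\Lambda,L,J,T)$, the two terms containing $c_1$ contribute at order $\delta^6$
\[
\frac{c_1\beta^2}{2L^3T^3}\big(\Gamma^2+|\bA|^2-3(\bA\cdot\bn)^2\big)
=\frac{c_1\beta^2}{2L^3T^3}\big(\Lambda^2-3(\bA\cdot\bn)^2\big).
\]
So the coefficient of $\delta^6$ is a function of $(\Lambda,L,J,T)$ plus
\[
f=a|\bA|^2+b(\bA\cdot\bn)^2=(\Lambda^2-\Gamma^2)\Big(a+b\Big(1-\frac{J^2}{\Gamma^2}\Big)\sin^2\gamma\Big).
\]
Here $a,b$ depend only on $(\Lambda,L,T)$. The coefficient $a$ comes from the quadrupole alone, so $a\ne0$.

Put $w(\gamma)=a+b(1-J^2/\Lambda^2)\sin^2\gamma$, and suppose that $w$ does not vanish. For small values of $f$ with the sign of $a$, the level curves near $\Gamma=\Lambda$ are graphs over $\gamma$ contained in $|J|<\Gamma<\Lambda$. On them
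\[
\Lambda^2-\Gamma^2=\frac fw+\frac{bJ^2\sin^2\gamma}{\Lambda^4w^3}f^2+O(f^3).
\]
Their action $\bar\Gamma(f)=\frac1{2\pi}\int\Gamma\,d\gamma$ satisfies $\bar\Gamma'(0)\ne0$ and
\[
\bar\Gamma''(0)=-\frac1{8\pi\Lambda^3}\int_0^{2\pi}\Big(\frac1{w^2}+\frac{4bJ^2\sin^2\gamma}{\Lambda^2w^3}\Big)d\gamma .
\]
As $J\to\Lambda$ we have $w\to a$ and $\bar\Gamma''(0)\to-(a+2b)/(4\Lambda^3a^3)$. If $a+2b\ne0$, we take $J$ close to $\Lambda$. If $a+2b=0$, we take $J=0$, and then $w=a(1-\frac12\sin^2\gamma)$ and $\bar\Gamma''(0)<0$. In both cases we obtain a band of closed level curves on which $\pa^2f/\pa\bar\Gamma^2\ne0$.

Since $\pa_JF\ne0$, we can remove the dependence on $g$ from the terms of order $\delta^7,\dots,\delta^{K-1}$. A term of order $\delta^j$ needs a generating function of order $\delta^{j-5}$, and produces corrections of order $\delta^{j+1}$. The only angle left is then $\gamma$. We pass to the action-angle variables of $f+O(\delta)$ in the band just found.

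\smallskip
{\bf Step 5. Conclusion.}
In both cases we have nodal action-angle coordinates in which $H_k$ is a function of the actions plus $O(\delta^K)$. We group the actions as $I$, $L$, $(J,T)$ and, if $k=2$, $\bar\Gamma$. To these groups we assign the exponents $0,2,j$ if $k\ge3$, and $0,2,5,6$ if $k=2$.

Each diagonal block of the Hessian is $\delta$ to the corresponding exponent, times a matrix which tends to an invertible one. Each off-diagonal block is bounded by $\delta$ to the larger of its two exponents. If we divide the rows by these powers of $\delta$, we obtain an invertible block triangular matrix plus $O(\delta)$. Hence the inverse of the Hessian is $O(\delta^{-6})$. In terms of the canonical actions $L/\delta$ and $T/\delta$ it is $O(\delta^{-8})$.

Proposition~\ref{kolm} now applies with $\rho=\delta^9$, provided that we chose $K>9B$ and that $\delta$ is small. This gives \eqref{KNF} in nodal coordinates. There are no collisions, because there are none in the inner system and particle $k$ stays far from it.

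Finally, $\bT/|\bT|=\bn+O(\delta)$ and $x\cdot\bn=0$. So the mean quadrupole of the particles $0,\dots,k$ in the direction of $\bT$ is
\[
\delta^{-4}\Big(\frac{e_kM_{k-1}^2+Q_{k-1}m_k^2}{M_k^2}\av{|x|^2}+O(\delta)\Big).
\]
It is not zero if $k<N$, by \eqref{H2}.
\end{proof}

\subsection{Proof of Theorem~\ref{atoms}}

Take a torus $I=0$ given by Proposition~\ref{hier} with $k=N$. Fix the direction of its angular momentum, and let the center of mass be at rest at the origin. We obtain a Coulomb torus with $\ell=3N-1$ and non-zero angular momentum. Since $2\ell+8=2n$, the spectral condition holds with $\cE^s=\cE^u=0$.

In the canonical coordinates, the columns of $\hat Z_1$ are the coordinate vectors of $\theta$ and of the center of mass. For $Y$ we start from the coordinate vectors of $I$ and of the total momentum. Their symplectic products with $\hat Z_2$ are derivatives of components of the angular momentum, and they are constant on the torus. We cancel them by adding constant combinations of the columns of $\hat Z_2$, which does not change $(\pa-A_*)Y$. By \eqref{KNF}, the matrix $S$ is block diagonal, with blocks $S_0$ and $M_N^{-1}\Id$. So the torus is non-degenerate.

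Let $\mathcal O_c$ be the set of Diophantine vectors for which \eqref{inv} has a solution as in Theorem~\ref{atoms}, with speed of light $c$. It is the projection of a Borel subset of the separable space $\RR^\ell\times C^r$, and so it is Lebesgue measurable. The property that $(q,\pa q)$ is an embedding is open in $C^2$. Hence Theorem~\ref{main} shows that the union of the sets $\mathcal O_c$, $c=1,2,\dots$, contains all the frequencies of Proposition~\ref{hier}. One of these sets therefore has positive measure.

If $x(t)$ solves \eqref{WF} with speed of light $c$, then $\lambda^2x(\lambda^{-3}t)$ solves it with speed of light $c/\lambda$ and the same masses and charges. Thus $\mathcal O_{c/\lambda}=\lambda^{-3}\mathcal O_c$, and $\mathcal O_c$ has positive measure for every $c>0$.\qed

\end{document}
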